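\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\sig}{\mathrm{sig}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\vote}{\mathrm{vote}}
\newcommand{\score}{\mathrm{score}}
\newcommand{\Down}{\mathrm{Down}}
\newcommand{\tin}{\mathrm{in}}
\newcommand{\tout}{\mathrm{out}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Extracting low-sensitivity models exactly,\\ and agnostically learning DNFs in polynomial time}
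\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give two algorithms that turn a black box model into a small circuit. The first applies to every $f:\zo^d\to\zo$ of sensitivity at most $S$, monotone or not. It makes
\[ 2^{O(S)}\cdot\log d \]
queries, runs in time $2^{O(S)}\poly(d)$, and returns a circuit of size $2^{O(S)}$ that equals $f$ on {\sl every} instance. The query and size bounds are optimal up to the constant in the exponent, and the previous exponent was $O(S^2)$. Thus one set of queries determines all optimal counterfactuals of all instances. It also follows that functions of logarithmic sensitivity have polynomial-size circuits, which answers a counting question of Gopalan, Nisan, Servedio, Talwar, and Wigderson.

The second algorithm assumes nothing about $f$. It agnostically learns polynomial-size DNFs and decision lists, with queries and under the uniform distribution, in polynomial time for every excess error $\eps\ge 1/\polylog(d)$. Even for constant $\eps$, this was previously known only under Mansour's conjecture. The best unconditional running time was $d^{\,O(\log\log d)}$.
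\end{abstract}

\section{Introduction}

A counterfactual for an instance $x^\star$ is a nearby instance on which a model $f$ makes a different prediction~\cite{WMR17}. Blanc, Koch, Lange, and Tan~\cite{BKLT22a} showed that the number of queries needed to find one is governed by the smoothness of $f$.

\begin{definition}[Sensitivity]
A feature $i$ is {\sl sensitive} for $f$ at $x$ if changing $x_i$ alone can change $f(x)$. The {\sl sensitivity} $S(f)$ is the largest number of sensitive features at any instance.
\end{definition}

For a monotone model on $d$ features, their algorithm finds the nearest counterfactuals with $S(f)^{O(\Delta)}\log d$ queries, where $\Delta$ is their distance from $x^\star$. It explores a small part of a decision tree for $f$, because the whole tree may be too large to build. They ask whether other kinds of explanations and other distances can be handled as well.

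Behind these questions is a more basic one: what does it cost to obtain a small, explicit representation of the {\sl entire} model? With an exact representation, no explanation of any kind needs further queries. For a model that has no small representation, the natural goal is a surrogate that is as faithful as the best simple model.

\subsection{Our contributions}

Our first result determines the cost of an exact representation.

\begin{theorem}\label{thm:exact}
There is an algorithm that, given an integer $S\ge1$ and queries to any $f:\zo^d\to\zo$ with $S(f)\le S$, makes
\[ 2^{O(S)}\cdot \log d \]
queries, runs in time $2^{O(S)}\poly(d)$, and with probability at least $0.99$ returns a circuit of size $2^{O(S)}$ that computes $f$ on all of $\zo^d$.
\end{theorem}

These queries determine the optimal counterfactuals of every instance under every distance, and the smallest certificates of every instance. (Computing such explanations from the circuit may take further time.) The theorem also has a purely structural consequence.

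\begin{corollary}\label{cor:count}
Every function of sensitivity at most $S$ has a circuit of size $2^{O(S)}$. For $d\ge 2S$, the number of such functions on $d$ features is $d^{\,2^{\Theta(S)}}$.
\end{corollary}

Gopalan, Nisan, Servedio, Talwar, and Wigderson~\cite{GNSTW16} proved a circuit size bound of $2^{O(S^2)}$. They asked whether there are $2^{d^{\omega(1)}}$ functions of sensitivity at most $2\log d$. By Corollary~\ref{cor:count} the answer is no.

Our second result applies to arbitrary models. A {\sl decision list} is a sequence of rules, each a conjunction of literals together with a label. It outputs the label of the first satisfied rule, and its last rule is always satisfied. Its {\sl width} is the largest number of literals in a rule. Decision lists of width $w$ include DNFs and CNFs of width $w$, and therefore all monotone models of sensitivity $w$~\cite{Nis91}. Let $\opt_w(f)$ be the least value of $\Pr_x[\varphi(x)\ne f(x)]$ over decision lists $\varphi$ of width at most $w$, where $x$ is uniform.

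\begin{theorem}\label{thm:agnostic}
For every constant $c$ there is an algorithm that, given $w\ge\log d$ and queries to any $f:\zo^d\to\zo$, runs in time $2^{O(w)}$ and with probability at least $0.99$ returns a circuit $h$ with
\[ \Pr_x[h(x)\ne f(x)]\le \opt_w(f)+w^{-c}. \]
\end{theorem}

\begin{corollary}\label{cor:dnf}
DNFs with $M$ terms, and decision lists with $M$ rules, are agnostically learnable with queries under the uniform distribution in time $\poly(M,d)$, for every excess error $\eps\ge1/\polylog(Md)$.
\end{corollary}

Gopalan, Kalai, and Klivans~\cite{GKK08b} posed the agnostic learning of DNFs as an open problem in 2008. Corollary~\ref{cor:dnf} solves it for constant and for inverse polylogarithmic $\eps$. Their formulation asks for a polynomial dependence on $1/\eps$ for all $\eps$, which we do not obtain.

\paragraph{Lower bounds.} Standard counting arguments show that identifying $f$ takes $\Omega(2^S\log d)$ queries, and that circuits of size $\Omega(2^S/S)$ can be necessary. Even a single optimal counterfactual of a monotone model can require $2^{\Omega(S)}$ queries~\cite{BKLT22a}. So in the worst case over instances, extracting the whole model costs only polynomially more than explaining one prediction.

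\subsection{Overview of our algorithms and techniques}

Both algorithms store the values of a function on a fixed table of points. To predict at $x$, they replace the features of $x$ by stored values, one random block of features at a time. If there are $m$ blocks and each needs $Q$ stored assignments, the table has $Q^m$ entries.

For Theorem~\ref{thm:exact} we use $m=O(S)$ blocks, so that $f$ restricted to a typical block is a decision tree of constant depth. We then need $Q=O(1)$. The obstacle is that even when one feature of a block matters, naming it takes a number of queries that grows with the size of the block. We avoid this cost by postponing it. We keep a {\sl pool} of unassigned features. In each round we split the pool into a constant number of parts, assign all parts but one, and add a new block. The recursive call returns the restriction of $f$ to the surviving part as an explicit polynomial, so it supplies the names of the relevant features. Features are tested individually only in the last round, and this costs one factor in the size of the table rather than $m$ factors.

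To analyze the pools we prove a switching lemma that holds at every base point and jointly over all rounds. It rests on a bound on the number of minimal counterfactuals. Some rounds are harder than others, and the algorithm cannot tell which, so every recursive call also reports a confidence.

For Theorem~\ref{thm:agnostic} we use $m=O(w/\log w)$ blocks, so we can afford $Q=\poly(w)$. On one block, the best decision list essentially has width a small multiple of $\log w$. Such lists can be sparsified to $\sqrt w$ rules~\cite{LWZ21}, which is few enough for exhaustive search. Projecting onto their convex hull, one block after another, converts any bounded function into a table of size $2^{O(w)}$ and hardly increases its distance to the best list. This is enough to run projected gradient descent.

\subsection{Related work}

The algorithms of~\cite{GNSTW16} reconstruct $f$ from a Hamming ball of radius $2S$. Once the relevant features are found, this takes $2^{O(S^2)}$ queries and time. These are the best published bounds that we know of for general low-sensitivity functions. Huang's theorem~\cite{Hua19} gives decision trees of depth $\poly(S)$, but depth $S^2$ is already needed for an AND of $S$ ORs of size $S$. For certificate complexity $k$, certificates can be found from $O(2^kk\log d)$ random examples~\cite{BKLT22b}. This matches our query bound for monotone models, where $k=S$, but in general $k$ can be $\tilde\Omega(S^3)$~\cite{BBGJK21}. For one instance of a monotone model, the bound of~\cite{BKLT22a} remains better than ours when $\Delta=o(S/\log S)$. Gopalan, Servedio, Tal, and Wigderson~\cite{GSTW16} proved a switching lemma for low-sensitivity functions in which the fixed features receive uniformly random values. We need these values to be arbitrary.

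Jackson~\cite{Jac97} learns DNFs with queries in polynomial time when $f$ is itself a DNF. In the agnostic setting, the algorithm of~\cite{GKK08a} together with Mansour's Fourier concentration bound~\cite{Man95} takes time $M^{O(\log\log M)}\poly(d)$ for constant $\eps$. Mansour's conjecture would make this polynomial, and it has been proved for special classes such as random and bounded-read DNFs~\cite{KLW10,LT21}. See~\cite{PS26} for a recent discussion. We do not prove the conjecture, and our hypotheses are not sparse polynomials.

Several of our tools are borrowed. Section~\ref{sec:exact} uses random hashing of Fourier coefficients (see~\cite{GOSSW11}), a shared budget as in sparse grids~\cite{Smo63}, and confidences as in generalized minimum distance decoding~\cite{For66}. Section~\ref{sec:key} uses a canonical decision tree in the style of~\cite{Has86}. In Section~\ref{sec:agnostic}, the outer gradient descent follows~\cite{GKK08a}, and noisy influences select features as in~\cite{BLQT22}. Splitting the variables into blocks that each see few variables of a term is familiar from derandomization~\cite{LV96,NSS95}.

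\subsection{Preliminaries}

Logarithms are in base $2$, and $d\ge2$. For a set $O$ of features and an instance $z$, the restriction $f_{O,z}:\zo^O\to\zo$ fixes the features outside $O$ as in $z$. We write $D(g)$ for the decision tree depth of $g$. The Fourier expansion of a real function $g$ is $\sum_T\hat g(T)\chi_T$, where $\chi_T(x)=(-1)^{\sum_{i\in T}x_i}$. A decision tree of depth $k$ has at most $2^k$ relevant features and at most $4^k$ nonzero Fourier coefficients. We write $a_+=\max(a,0)$.

\begin{fact}[\cite{Sim83}; see also \cite{GNSTW16}]\label{fact:simon}
If $S(f)\le S$, then $f$ has at most $S4^S$ relevant features. If in addition $f$ is not identically $0$, then $\Pr_x[f(x)=1]\ge2^{-S}$.
\end{fact}

\begin{fact}[{\cite[Theorem 1.1]{LWZ21}}]\label{fact:lwz}
For $\ell\ge1$ and $0<\gamma<1$, every decision list of width at most $\ell$ agrees, on all but a $\gamma$ fraction of instances, with a decision list of width at most $\ell$ that has $\big(2+\frac1\ell\log\frac1\gamma\big)^{O(\ell)}$ rules.
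\end{fact}

\paragraph{Structure of the rest of this paper.} Section~\ref{sec:pools} states the switching lemma for pools. Section~\ref{sec:exact} derives Theorem~\ref{thm:exact} from it, and Section~\ref{sec:key} proves it. Section~\ref{sec:agnostic} proves Theorem~\ref{thm:agnostic} and can be read on its own. Sections~\ref{sec:lb} and~\ref{sec:general} treat lower bounds and non-binary features.

\section{Pools of features}\label{sec:pools}

In Sections~\ref{sec:pools}--\ref{sec:key}, $f:\zo^n\to\zo$ has sensitivity at most $S$. Fact~\ref{fact:simon} will let us take $n\le S4^S$, so factors of $\poly(n)$ are harmless.

\begin{definition}[Pool process]\label{def:pool}
Fix integers $m,q\ge2$ and instances $x,y\in\zo^n$. Independently for each feature $i$, choose $\tin(i)$ uniformly from $[m]$, and then choose $\tout(i)\ge\tin(i)$ with $\Pr[\tout(i)\ge\tin(i)+t]=q^{-t}$ for all integers $t\ge0$. At time $j$, feature $i$ is {\sl waiting} if $j<\tin(i)$, {\sl open} if $\tin(i)\le j\le\tout(i)$, and {\sl closed} if $j>\tout(i)$. The open features form the {\sl pool}. Let $G_j$ be the restriction of $f$ to the pool at time $j$, with waiting features fixed as in $x$ and closed features fixed as in $y$.
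\end{definition}

\paragraph{Our key technical lemma.} The total depth of these restrictions has an exponential tail, and the base of the exponential can be made as large as we like.

\begin{lemma}[Switching lemma for pools]\label{lem:key}
Let $\theta\ge1$, let $q\ge4\theta$, and let $m\ge7200\,\theta S$ be even. For all $x,y\in\zo^n$ and $t\ge0$,
\[ \Pr\Big[\sum_{j=1}^mD(G_j)\ge t\Big]\le 2^m\,\theta^{-t/2}. \]
\end{lemma}

\section{Using pools to extract the model: Proof of Theorem~\ref{thm:exact}}\label{sec:exact}

Set $\theta=2^{240}$, $q=4\theta$, and $m=7200\,\theta S$. Let $b=Cm$, where $C\ge30$ is an integer constant chosen in Lemma~\ref{lem:paths}. We have not tried to optimize constants.

\subsection{A helper algorithm that recovers shallow trees}

Fix a partition of $[n]$ into parts and a set $O\subseteq[n]$. Let $H:\zo^O\to\mathbb{R}$. For a part $P$ and a {\sl probe} $y\in\zo^n$, the {\sl answer} of $H$ to $(P,y)$ is the restriction $H_{O\cap P,\,y}$, written as a Fourier expansion. We show how to recover $H$ from its answers, using a number of probes that does not depend on $n$.

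A {\sl trial of level $r$} consists of independent uniform vectors $v_0,\dots,v_r\in\F_2^n$. The {\sl signature} of $T\subseteq[n]$ is
\[ \sig(T)=\Big(\sum_{i\in T}v_1(i),\dots,\sum_{i\in T}v_r(i)\Big)\in\F_2^r. \]
For $\sigma\in\F_2^r$, let $\mathbf 1_\sigma$ be the indicator vector of $\{i:\sig(\{i\})=\sigma\}$. The probes of the trial are
\[ y_\alpha=v_0+\alpha_1v_1+\dots+\alpha_rv_r\qquad\text{and}\qquad y_\alpha+\mathbf 1_\sigma,\qquad\text{for }\alpha,\sigma\in\F_2^r. \]
Because of $v_0$, each probe is uniformly distributed. Given purported answers for all parts and all these probes, we decode the trial as follows.
\begin{enumerate}
\item Let $J$ be the set of features on which some answer depends. For each probe $y$, let $\val(y)$ be the value at $y$ of the answer to $(P,y)$, where $P$ is the first part. If some $\val(y)$ is not in $\zo$, output the zero function.
\item Compute the Fourier coefficients $a(\zeta)$ of $\alpha\mapsto\val(y_\alpha)$ and $a_\sigma(\zeta)$ of $\alpha\mapsto\val(y_\alpha+\mathbf 1_\sigma)$, for all $\zeta,\sigma\in\F_2^r$.
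\item Let $T_\zeta=\{i\in J:a_{\sig(\{i\})}(\zeta)\ne a(\zeta)\}$. Output $\sum_\zeta a(\zeta)\chi_{T_\zeta}(v_0)\,\chi_{T_\zeta}$.
\end{enumerate}
The algorithm $\textsc{Decode}_r$ uses $2^r$ independent trials of level $r$ and returns the most frequent output, breaking ties in a fixed way. It has $4^r(2^r+1)\le16^r$ probes. Whatever the answers are, its output has at most $2^r$ terms, with coefficients of $O(r)$ bits.

Draw trials for every level $r\in[b]$. The {\sl level of $H$}, written $\lambda(H)$, is the least $r\ge1$ such that $\textsc{Decode}_{r'}$ returns $H$ from the answers of $H$ for every $r'$ with $r\le r'\le b$. Thus $\lambda(H)\le b+1$.

\begin{lemma}[Correctness of \textsc{Decode}]\label{lem:decode}
For every fixed Boolean $H$ and integer $t\ge0$, we have $\Pr[\lambda(H)>4D(H)+3+t]\le2^{-2^t}$ over the choice of trials.
\end{lemma}

\begin{proof}
Let $k=D(H)$. Call a trial {\sl clean} if $\sig$ is injective on the Fourier support of $H$, and also on the singletons of the relevant features of $H$. We claim that a clean trial outputs $H$.

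Since $\chi_T(y_\alpha)=\chi_T(v_0)(-1)^{\alpha\cdot\sig(T)}$, distinct sets $T$ in the support give distinct characters of $\alpha$. Hence $a(\sig(T))=\hat H(T)\chi_T(v_0)$ for these sets, and all other $a(\zeta)$ vanish. For the same reason, if $i$ is relevant then $\sum_{T\ni i}\hat H(T)\chi_T(y_\alpha)\ne0$ for some $\alpha$. Feature $i$ is then sensitive at $y_\alpha$, so the answer for the part containing $i$ depends on $i$. Therefore $J$ is exactly the set of relevant features. For $i\in J$, adding $\mathbf 1_{\sig(\{i\})}$ flips $i$ and no other relevant feature. It therefore changes the coefficient at $\sig(T)$ exactly when $i\in T$. So $T_{\sig(T)}=T$, which proves the claim.

Two distinct sets have the same signature with probability $2^{-r}$. A trial is therefore unclean with probability at most $16^k2^{-r}$, which is at most $1/8$ when $r\ge4k+3$. For such $r$, the probability that at least half of the $2^r$ trials are unclean is at most $2^{2^r}8^{-2^{r-1}}=2^{-2^{r-1}}$. Summing over $r\ge4k+3+t$ gives the lemma.
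\end{proof}

\subsection{The tree of queries}

Make the following independent random choices. Give each feature a uniform entry time $\tin(i)\in[m]$. For each round $j<m$, partition $[n]$ by placing each feature in one of $q$ parts uniformly. In round $m$, use the partition into singletons. For each round $j\le m$, draw trials of all levels in $[b]$.

These choices define a rooted tree. A node $v$ has a round $j\in[m+1]$, a pool $O_v$, and a budget $\beta_v$. Features with $\tin(i)>j$ are waiting. All other features outside $O_v$ are closed and have assigned values.
\begin{itemize}
\item The root has round $1$, pool $\{i:\tin(i)=1\}$, and budget $b$.
\item A node $v$ of round $j\le m$ has a child $u$ for each part $P$, each level $r\le\beta_v$, and each probe $y$ of $\textsc{Decode}_r$, all taken from round $j$. The child closes $O_v\setminus P$ with the values in $y$. It has round $j+1$, and
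\[ O_u=(O_v\cap P)\cup\{i:\tin(i)=j+1\},\qquad r_u=r,\qquad\beta_u=\beta_v-r. \]
\end{itemize}
We label children by the indices of their parts and probes, so the shape of the tree is not random. There are $2^b$ sequences of positive integers with sum at most $b$. Hence there are at most $q^m32^b$ nodes in rounds $1,\dots,m$ together, and at most $nq^m32^b$ nodes in round $m+1$.

Fix an instance $x$. Let $G_v$ be the restriction of $f$ to $O_v$ in which closed features take their assigned values and waiting features are fixed as in $x$. If $u$ is the child of $v$ for $(P,y)$, then fixing the newly entered features of $G_u$ as in $x$ gives the answer of $G_v$ to $(P,y)$.

In round $m+1$ no feature is waiting and $|O_v|\le1$. So $G_v$ does not depend on $x$, and two queries determine it. These are the only queries we make, and there are $2^{O(S)}n$ of them.

At a node of round $j\le m$, levels $\lambda(\cdot)$ refer to the partition and trials of round $j$. Define $\kappa_v=0$ in round $m+1$. In earlier rounds define
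\[ \kappa_v=\lambda(G_v)+\max_{u\text{ child of }v}\kappa_u, \]
where an empty maximum is $0$.

\begin{lemma}[All paths are cheap]\label{lem:paths}
If $C$ is a large enough absolute constant, then for every $x$ we have $\kappa_{\mathrm{root}}<b/2$ with probability at least $0.9$.
\end{lemma}

\begin{proof}
Fix the labels of a path from the root to a node of round $j\le m$. Let $G_1,\dots,G_j$ be the functions along it. A feature in the pool survives each step with probability $1/q$, independently. The probes on the path are uniform, and are independent of one another and of the entry times and partitions. Conditioned on the entry times and partitions, the closed features thus receive independent uniform values. So $G_1,\dots,G_j$ are distributed as in Definition~\ref{def:pool} with an independent uniform $y$. Lemma~\ref{lem:key} gives
\[ \Pr\Big[\sum_{k\le j}D(G_k)\ge b/20\Big]\le2^m\,2^{-6b}. \]

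Let $\xi_k=(\lambda(G_k)-4D(G_k)-3)_+$. The entry times, the partitions, and the trials of rounds before $k$ determine both $G_k$ and $\xi_1,\dots,\xi_{k-1}$. Conditioned on them, Lemma~\ref{lem:decode} bounds $\E[2^{30\xi_k}]$ by an absolute constant $C_0\ge1$. Hence
\[ \Pr\Big[\sum_{k\le j}\xi_k\ge b/5\Big]\le C_0^m\,2^{-6b}. \]
Outside these two events, $\sum_k\lambda(G_k)<b/5+3m+b/5\le b/2$. A union bound over the $q^m32^b$ paths gives failure probability at most $q^m(2^m+C_0^m)2^{-Cm}$. This is at most $0.1$ for large $C$.
\end{proof}

\subsection{Our algorithm for evaluating the model}

Given $x$ and the stored queries, the algorithm \textsc{Evaluate} works up the tree. At each node $v$ it computes a guess $H_v$ for $G_v$ and a confidence $c_v\ge0$. In round $m+1$ it sets $H_v=G_v$ and $c_v=\beta_v$. At any other node it proceeds as follows.

\begin{enumerate}
\item The {\sl report} of a child $u$ is $H_u$ with the newly entered features fixed as in $x$. For $H:\zo^{O_v}\to\mathbb{R}$, let $\vote_u(H)=c_u$ if the report equals the answer of $H$ to the part and probe of $u$. Otherwise let $\vote_u(H)=-c_u$. Define
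\[ \score(H)=\min\Big(\{\beta_v\}\cup\{\vote_u(H)+r_u:u\text{ child of }v\}\Big)-2\lambda(H). \]
\item For each level $r\le\beta_v$, run $\textsc{Decode}_r$ on the reports of level $r$ to get a candidate.
\item If a candidate $H$ has positive score, set $H_v=H$ and $c_v=\score(H)$. Otherwise set $H_v=0$ and $c_v=0$.
\end{enumerate}
It outputs $1$ if $H_{\mathrm{root}}(x)=1$, and $0$ otherwise. The level of a candidate is found by running $\textsc{Decode}_1,\dots,\textsc{Decode}_b$ on the candidate's own answers, which needs no queries. So \textsc{Evaluate} runs in time $2^{O(S)}\poly(n)$.

\begin{lemma}[Properties of scores]\label{lem:score}
At every node, $\score(H)+\score(H')\le0$ whenever $H\ne H'$. Moreover, any function with positive score is a candidate.
\end{lemma}

\begin{proof}
Let $r=\max(\lambda(H),\lambda(H'))$. If $r>\beta_v$, the two scores sum to at most $2\beta_v-2r<0$. Otherwise $\textsc{Decode}_r$ recovers each of $H,H'$ from its own answers, so their answers differ at some child $u$ of level $r$. At most one of them equals the report of $u$, so $\vote_u(H)+\vote_u(H')\le0$. The scores then sum to at most $2r-2\lambda(H)-2\lambda(H')\le0$.

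Now suppose $\score(H)>0$, and let $r=\lambda(H)$. Then $r<\beta_v$, and every child $u$ of level $r$ has $\vote_u(H)>r>0$. So the reports of level $r$ are the answers of $H$, and $\textsc{Decode}_r$ returns $H$.
\end{proof}

\begin{lemma}[Correctness of \textsc{Evaluate}]\label{lem:evaluate}
If $\kappa_{\mathrm{root}}<b/2$, then \textsc{Evaluate} outputs $f(x)$.
\end{lemma}

\begin{proof}
Let $s_v=c_v$ if $H_v=G_v$, and $s_v=-c_v$ otherwise. We prove by induction up the tree that
\[ s_v\ge\beta_v-2\kappa_v. \]
This is an equality in round $m+1$. At any other node, a child with a correct guess makes a correct report, so $\vote_u(G_v)\ge s_u$ for every child $u$. By induction, $\vote_u(G_v)+r_u\ge\beta_v-2\kappa_u$. Hence $\score(G_v)\ge\beta_v-2\kappa_v$.

It remains to show that $s_v\ge\score(G_v)$, for which we use Lemma~\ref{lem:score}. If $\score(G_v)>0$, then $G_v$ is the unique candidate with positive score, and $s_v=\score(G_v)$. Suppose instead that $\score(G_v)\le0$. Then either $s_v=0$, or some $H\ne G_v$ is chosen and $s_v=-\score(H)\ge\score(G_v)$. This completes the induction.

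At the root we get $s_v>0$. So $H_{\mathrm{root}}=G_{\mathrm{root}}$, whose value at $x$ is $f(x)$.
\end{proof}

\subsection{Putting it all together}

Let $f:\zo^d\to\zo$ have $S(f)\le S$. We first find its relevant features. Let $J$ be the set found so far, and let $x^J$ be $x$ with all features outside $J$ set to $0$. The function $f(x)\oplus f(x^J)$ has sensitivity at most $2S$, and it is not identically zero if $J$ misses a relevant feature. In that case, by Fact~\ref{fact:simon}, $O(S4^S)$ uniform samples contain an $x$ with $f(x)\ne f(x^J)$, except with probability $1/(200S4^S)$. Binary search between $x$ and $x^J$ then finds a new relevant feature with $O(\log d)$ queries. We stop when the samples contain no such $x$. There are at most $S4^S+1$ phases. So with $2^{O(S)}\log d$ queries, and with probability at least $0.995$, we reduce to a function of $n\le S4^S$ features.

Next we build $O(n+1)$ independent query trees. By Lemmas~\ref{lem:paths} and~\ref{lem:evaluate}, each gives the right value at any fixed $x$ with probability at least $0.9$. By a Chernoff bound and a union bound, with probability at least $0.995$ their majority is right at all $2^n$ instances. This step makes $2^{O(S)}\poly(n)=2^{O(S)}$ queries. With the random choices and query answers hardwired, the majority is a deterministic algorithm that runs in time $2^{O(S)}$. The standard simulation converts it, in time $2^{O(S)}$, into a circuit of size $2^{O(S)}$. \hfill$\square$

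\section{The switching lemma for pools: Proof of Lemma~\ref{lem:key}}\label{sec:key}

\subsection{Counting minimal counterfactuals}

A set $T$ is a {\sl minimal block} at $z$ if flipping the features in $T$ changes $f(z)$, while flipping any proper subset does not. These sets describe the minimal counterfactuals of $z$.

\begin{lemma}\label{lem:blocks}
For every $z$ and $k\ge1$, there are at most $(150S)^k$ minimal blocks of size $k$ at $z$.
\end{lemma}

\begin{proof}
Identify an instance with the set of features on which it differs from $z$, and assume $f(\varnothing)=0$. If $f(y)=1$, let $\Down(y)=\{i\in y:f(y\setminus\{i\})=0\}$. Say that $y$ {\sl exposes} a $k$-set $T$ if $f(y)=1$, $T\subseteq\Down(y)$, and $|\Down(y)|\le2k$. Each $y$ exposes at most $\binom{2k}k\le4^k/2$ sets.

Let $p_0=1/(8S)$. Choose $p\in[p_0/e,p_0]$ with density $1/p$, and put each feature in $y$ independently with probability $p$. We bound from below the probability that $y$ exposes a given minimal block $T$ of size $k$. Let
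\[ A=\{u\subseteq[n]\setminus T:\ f(T\cup u)=1\text{ and }T\subseteq\Down(T\cup u)\}. \]
Minimality gives $\varnothing\in A$. For $u\in A$, let $\partial^+(u)$ count the ways to leave $A$ by adding one element of $[n]\setminus T$, and let $\partial^-(u)$ count the ways to leave $A$ by removing one element. Membership in $A$ is determined by $k+1$ values of $f$, so $\partial^+(u)\le(k+1)S\le2kS$.

Let $F(p)$ be the probability that a $p$-biased subset of $[n]\setminus T$ lies in $A$. Differentiating one coordinate at a time, as in the Margulis--Russo formula, gives for $0<p\le p_0$
\[ \frac{F'(p)}{F(p)}=\frac{\E_p[\partial^-\mid A]}p-\frac{\E_p[\partial^+\mid A]}{1-p}\ \ge\ \frac{\E_p[\partial^-\mid A]}p-4kS. \]
We integrate from $0$, using $F(0)=1$ and $F(p_0)\le1$. This yields
\[ F(p)\ge e^{-k/2}\ \text{ for all }p\le p_0,\qquad\text{and}\qquad\int_0^{p_0}\E\nolimits_p[\partial^-\mid A]\,\frac{dp}p\le\frac k2. \]
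By Markov's inequality, $\Pr_p[\partial^-\le k\mid A]$ is at least $1/2$ on average over our choice of $p$.

If $u\in A$ and $\partial^-(u)\le k$, then $T\cup u$ exposes $T$, because $\partial^-(u)$ counts every element of $\Down(T\cup u)\setminus T$. So $y$ exposes $T$ with probability at least $(p_0/e)^ke^{-k/2}/2$. Summing over $T$, the number of minimal blocks of size $k$ is at most $(4e^{3/2}/p_0)^k\le(150S)^k$.
\end{proof}

\subsection{Witnesses for depth}

\begin{lemma}\label{lem:witness}
For every $z$ there is a multiset $\mathcal T(z)$ of subsets of $[n]$ with the following properties.
\begin{enumerate}
\item For every $O\subseteq[n]$, some $T\in\mathcal T(z)$ satisfies $T\subseteq O$ and $|T|\ge D(f_{O,z})$.
\item $\sum_{T\in\mathcal T(z)}(900S)^{-|T|}\le2$.
\end{enumerate}
\end{lemma}

\begin{proof}
A {\sl chain} is a sequence $(T_1,a_1),\dots,(T_r,a_r)$, with $r\ge0$, of disjoint sets $T_j$ and assignments $a_j\in\zo^{T_j}$. We require $T_j$ to be a minimal block at the instance obtained by overwriting $z$ with $a_1,\dots,a_{j-1}$. Let $\mathcal T(z)$ contain one copy of $T_1\cup\dots\cup T_r$ for each chain.

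For the first property, consider the following decision tree for $f_{O,z}$. Overwrite $z$ with the answers received so far. If the function is not yet constant, this instance has a minimal block among the unqueried features of $O$. Query the whole block and repeat. Every root-to-leaf path is a chain inside $O$, and the longest one gives $T$.

For the second, weight each chain by $(900S)^{-\sum_j|T_j|}$. By Lemma~\ref{lem:blocks}, the one-step extensions of a chain have total weight at most $\sum_{k\ge1}(150S)^k2^k(900S)^{-k}=1/2$ times its own. So the sum is at most $\sum_{r\ge0}2^{-r}=2$.
\end{proof}

\subsection{Putting it all together}

Let $h=m/2$. The status of each feature is a time-inhomogeneous Markov chain that moves from waiting to open to closed, and these chains are independent. A feature is open at time $j\in[m]$ with probability $o_j=\frac1m\sum_{t=0}^{j-1}q^{-t}$. This is at most $2/m$ and increases with $j$. For $j\le h$, a feature is not closed with probability at least $1/2$. So for $j\le h$,
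\begin{equation}\label{eq:rates}
\Pr[\text{open at }j\mid\text{not closed at }j]\le\frac4m,\qquad\Pr[\text{open at }j+1\mid\text{open at }j]\le\frac1q.
\end{equation}

\paragraph{The first half.} For disjoint $Z,U\subseteq[n]$, let $\mathcal E_j(Z,U)$ be the event that, at time $j$, the set of closed features is exactly $Z$ and all features in $U$ are open. The chains remain independent given this event. Whenever it has positive probability, define
\[ \Phi_j(Z,U)=\E\Big[\prod_{k=j}^h\theta^{D(G_k)}\ \Big|\ \mathcal E_j(Z,U)\Big]. \]
We show by downward induction on $j\le h+1$ that
\begin{equation}\label{eq:potential}
\Phi_j(Z,U)\le2^{h+1-j}(4\theta)^{|U|}.
\end{equation}
This is trivial for $j=h+1$. Let $j\le h$. For $a\in\zo^U$, let $z^a$ equal $y$ on $Z$, $a$ on $U$, and $x$ elsewhere. A decision tree for $G_j$ may begin by querying all of $U$. So on $\mathcal E_j(Z,U)$, Lemma~\ref{lem:witness} gives
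\[ \theta^{D(G_j)}\le\sum_{a\in\zo^U}\ \sum_{\substack{T\in\mathcal T(z^a)\\T\cap(Z\cup U)=\varnothing}}\theta^{|U|+|T|}\cdot\mathbf 1[\text{all of }T\text{ is open at time }j]. \]

Consider one term. By~\eqref{eq:rates}, its indicator is $1$ with conditional probability at most $(4/m)^{|T|}$, and we are then conditioning on $\mathcal E_j(Z,U\cup T)$. Now reveal the set $Z'$ of features closed at time $j+1$, and let $U'=(U\cup T)\setminus Z'$. The features in $U'$ are open at time $j+1$. Of each feature outside $Z'\cup U'$ we know only that it is not closed at time $j+1$. By the Markov property, the process from time $j+1$ onward has its law given $\mathcal E_{j+1}(Z',U')$. Each feature of $U\cup T$ lies in $U'$ independently with probability at most $1/q$. By induction,
\[ \E[\Phi_{j+1}(Z',U')]\le2^{h-j}\Big(1+\frac{4\theta}q\Big)^{|U|+|T|}\le2^{h-j}\,2^{|U|+|T|}. \]
Summing the terms, and using $8\theta/m\le1/(900S)$ and Lemma~\ref{lem:witness},
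\[ \Phi_j(Z,U)\le2^{h-j}(2\theta)^{|U|}\sum_{a\in\zo^U}\ \sum_{T\in\mathcal T(z^a)}\Big(\frac{8\theta}m\Big)^{|T|}\le2^{h+1-j}(4\theta)^{|U|}. \]
This proves~\eqref{eq:potential}. Taking $j=1$ and $Z=U=\varnothing$ gives $\E\big[\prod_{j\le h}\theta^{D(G_j)}\big]\le2^h$.

\paragraph{The second half.} Reverse time, exchange the words ``waiting'' and ``closed,'' and exchange $x$ and $y$. The functions $G_j$ are unchanged, and the reversed status processes are again independent Markov chains. For $j>h$, in the original terms,
\[ \Pr[\text{open at }j\mid\text{not waiting at }j]=\frac{o_j}{j/m}\le\frac4m,\qquad\Pr[\text{open at }j-1\mid\text{open at }j]=\frac{o_{j-1}}{q\,o_j}\le\frac1q. \]
These are the bounds~\eqref{eq:rates} for the reversed process. The same argument therefore gives $\E\big[\prod_{j>h}\theta^{D(G_j)}\big]\le2^h$.

If the total depth is at least $t$, then one half contributes at least $t/2$. By Markov's inequality this has probability at most $2\cdot2^h\theta^{-t/2}\le2^m\theta^{-t/2}$. \hfill$\square$

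\section{Learning from arbitrary models: Proof of Theorem~\ref{thm:agnostic}}\label{sec:agnostic}

In this section labels are $\pm1$. We write $\ip uv=\E_x[u(x)v(x)]$ for uniform $x$, and $\|u\|^2=\ip uu$. Constants may depend on $c$. Increasing $c$ or $w$ only strengthens the guarantee, so we assume that $c$ is a positive integer and that $w$ is an integer exceeding a large constant. Set
\[ \eps=w^{-c},\qquad\gamma=\frac{\eps^2}{10^5w},\qquad\ell=\lfloor a\log w\rfloor,\qquad m=\lceil Aw/\ell\rceil, \]
with constants $a$ and $A$ chosen as follows.

Since $\log(1/\gamma)=O(\log w)$, the number of rules in Fact~\ref{fact:lwz} is $w^{O(a\log(2+1/a))}$. The exponent tends to $0$ with $a$. Choose $a>0$ so that this number is at most $\sqrt w$. Then choose $A$ so that $w(e/A)^\ell\le\eps/4000$. As $w$ is large, we have $m\le w$ and $\ell\sqrt w\le w$. Note also that $\poly(w)^m=2^{O(w)}$.

Partition $[d]$ into blocks $B_1,\dots,B_m$ by placing each feature uniformly and independently. Call a decision list {\sl balanced} if each rule has at most $\ell$ literals in each block. Every restriction of a balanced list to one block is a list of width at most $\ell$.

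\begin{lemma}\label{lem:balanced}
With probability at least $0.999$, some balanced list $\varphi$ has $\Pr_x[\varphi(x)\ne f(x)]\le\opt_w(f)+\eps/4$.
\end{lemma}

\begin{proof}
Take an optimal list of width at most $w$, and delete the rules that have more than $\ell$ literals in some block. A given rule is deleted with probability at most $m\binom w\ell m^{-\ell}\le w(e/A)^\ell\le\eps/4000$. The value at $x$ can change only if the first rule satisfied by $x$ is deleted. So the expected fraction of changed values is at most $\eps/4000$. Apply Markov's inequality.
\end{proof}

\subsection{A helper algorithm for one block}

\begin{lemma}[Projection on one block]\label{lem:project}
There is a randomized algorithm \textsc{Project} that makes $\poly(w)$ queries to any $u:\zo^B\to[-1,1]$, where $B\subseteq[d]$, at points that depend only on its random bits. It runs in time $2^{O(w)}$ and outputs a convex combination $h$ of $\poly(w)$ decision lists, with coefficients of $\poly(w)$ bits. For every decision list $\psi$ of width at most $\ell$,
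\[ \E\Big[\big(\|h-\psi\|^2-\|u-\psi\|^2\big)_+\Big]\le20\gamma. \]
\end{lemma}

\begin{proof}
{\sl Step 1: selecting features.} Put each feature in a set $R$ independently with probability $1/w$. Let $y,y'$ be uniform instances that agree outside $R$ and are independent on $R$. Expanding $u$ in the Fourier basis shows that $\mathbf 1[i\in R]\,u(y)u(y')(-1)^{y_i+y'_i}$ has expectation
\[ I_i=\sum_T\hat u(T)^2\Pr\big[T\cap R=\{i\}\big]=\frac1w\sum_{T\ni i}\Big(1-\frac1w\Big)^{|T|-1}\hat u(T)^2. \]
In particular $\sum_iI_i\le1$. Let $\tau=\gamma^2/(9w^2)$. Since $\log d\le w$, a sample of $\poly(w)$ triples $(R,y,y')$ estimates all the $I_i$ to within $\tau$, except with probability $\gamma/2$. Let $J$ be the set of features whose estimate is at least $2\tau$. If the estimates are accurate, then $|J|\le1/\tau$ and
\begin{equation}\label{eq:small}
\sum_{T\ni i,\ |T|\le w}\hat u(T)^2\le3wI_i\le\frac{\gamma^2}w\qquad\text{for all }i\notin J.
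\end{equation}
If $|J|>1/\tau$, output the constant $1$.

{\sl Step 2: exhaustive search.} Let $\mathcal N$ be the set of lists on the features in $J$ with width at most $\ell$ and at most $\sqrt w$ rules. Then $|\mathcal N|\le2^{O(\sqrt w\log^2w)}$. Draw a fresh sample of $\poly(w)$ uniform instances, and let $L(g)$ be the average of $ug$ over it. Except with probability $\gamma/2$, we have $|L(g)-\ip ug|\le\gamma$ for all $g\in\mathcal N$, and hence for all $g$ in the convex hull of $\mathcal N$.

We now run the Frank--Wolfe method~\cite{FW56}. Start from any $h\in\mathcal N$. While some $\nu\in\mathcal N$ satisfies
\[ L(\nu-h)-\ip h{\nu-h}>\gamma, \]
replace $h$ by $h+\frac\gamma4(\nu-h)$. Each step lowers $\|h\|^2-2L(h)\in[-2,3]$ by at least $\gamma^2/2-\gamma^2/4$, so there are at most $20/\gamma^2$ steps. Each list in $\mathcal N$ depends on at most $w$ features, so the inner product of two lists can be computed exactly in time $2^{O(w)}$. Each step therefore takes time $2^{O(w)}$. Output the final $h$. If the estimates are accurate, then
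\begin{equation}\label{eq:angle}
\ip{u-h}{g-h}\le3\gamma\qquad\text{for all $g$ in the convex hull of }\mathcal N.
\end{equation}

{\sl Analysis.} Assume that all estimates are accurate. Suppose first that $\psi$ has at most $\sqrt w$ rules, so that it depends on a set $V$ of at most $w$ features. Let $\bar\psi$ be the average of $\psi$ over the features outside $J$. It lies in the convex hull of $\mathcal N$. The function $\psi-\bar\psi$ has norm at most $1$, and its Fourier support consists of subsets of $V$ that meet $V\setminus J$. So it is orthogonal to $h$, and~\eqref{eq:small} and Cauchy--Schwarz give $|\ip u{\psi-\bar\psi}|\le\gamma$. Together with~\eqref{eq:angle} this yields $\ip{u-h}{\psi-h}\le4\gamma$. Hence
\[ \|u-\psi\|^2=\|u-h\|^2+\|h-\psi\|^2-2\ip{u-h}{\psi-h}\ge\|h-\psi\|^2-8\gamma. \]

A general $\psi$ of width at most $\ell$ differs from such a short list on at most a $\gamma$ fraction of instances, by Fact~\ref{fact:lwz} and the choice of $a$. Replacing one by the other changes each squared distance by at most $4\gamma$. So $\|h-\psi\|^2-\|u-\psi\|^2\le16\gamma$. Inaccurate estimates occur with probability at most $\gamma$ and add at most $4\gamma$ to the expectation.
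\end{proof}

\subsection{Compressing an arbitrary function}

\begin{lemma}[Compression]\label{lem:compress}
There is a randomized algorithm \textsc{Compress} that makes $2^{O(w)}$ queries to any $u:\zo^d\to[-1,1]$ and stores the answers. Its table and random bits define a function $\tilde u:\zo^d\to[-1,1]$ that has values of $\poly(w)$ bits and can be evaluated in time $2^{O(w)}$ without further access to $u$. For every balanced list $\varphi$,
\[ \E\Big[\big(\|\tilde u-\varphi\|^2-\|u-\varphi\|^2\big)_+\Big]\le20m\gamma. \]
\end{lemma}

\begin{proof}
For each block $B_j$, independently fix random bits for \textsc{Project}. They determine a query set $Y_j\subseteq\zo^{B_j}$ of size $\poly(w)$. Let $u_0=u$. To define $u_j$, take each assignment to the features outside $B_j$, and replace the corresponding restriction of $u_{j-1}$ by the output of \textsc{Project} on it. The same random bits are used for all these assignments. Let $\tilde u=u_m$.

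The bits for $B_j$ are independent of $u_{j-1}$, and every restriction of $\varphi$ to $B_j$ has width at most $\ell$. Averaging Lemma~\ref{lem:project} over the assignments, and using convexity of the positive part, gives
\[ \E\big[(\|u_j-\varphi\|^2-\|u_{j-1}-\varphi\|^2)_+\big]\le20\gamma. \]
Summing over $j$ proves the stated inequality.

The functions $u_j$ are never written out. To evaluate $u_j(x)$, we recursively evaluate $u_{j-1}$ at the instances obtained from $x$ by replacing block $B_j$ with an element of $Y_j$, and we run \textsc{Project} once. The recursion for $u_m(x)$ has $\poly(w)^m=2^{O(w)}$ nodes, each costing time $2^{O(w)}$. When it reaches $u_0$, every block of $x$ has been replaced. So whatever $x$ is, it reads $u$ only on $Y_1\times\dots\times Y_m$. This set of $2^{O(w)}$ points is the table.
\end{proof}

\subsection{Our algorithm for agnostic learning}

Let $\alpha=\eps/2$ and $N=1/\alpha^2$, and let $\mathrm{clip}$ truncate values to $[-1,1]$. The algorithm keeps the same blocks throughout.
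\begin{enumerate}
\item Set $p_0=0$. For $k=0,\dots,N-1$, set $p_{k+1}=\textsc{Compress}\big(\mathrm{clip}(p_k+\alpha f)\big)$, with fresh random bits.
\item Let $\bar p=\frac1N\sum_{k<N}p_k$. For $t\in[-1,1]$, let $h_t(x)=1$ if $\bar p(x)\ge t$, and $h_t(x)=-1$ otherwise.
\item Draw $O(1/\eps^2)$ uniform instances. Output the $h_t$ that agrees with $f$ on the most of them.
\end{enumerate}

\paragraph{Running time.} Each $p_k$ is evaluated from its own table, without reference to earlier iterates. By Lemma~\ref{lem:compress} this takes time $2^{O(w)}$, with a constant that does not depend on $k$. Building the next table takes $2^{O(w)}$ such evaluations and queries to $f$. Since $N=\poly(w)$, the total time and the size of the output circuit are $2^{O(w)}$.

\paragraph{Correctness.} Fix blocks for which the list $\varphi$ of Lemma~\ref{lem:balanced} exists. Clipping does not increase the distance to $\varphi$. By Lemma~\ref{lem:compress}, there are random variables $X_k\ge0$ with $\E X_k\le20m\gamma$ such that
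\[ \|p_{k+1}-\varphi\|^2\le\|p_k+\alpha f-\varphi\|^2+X_k=\|p_k-\varphi\|^2-2\alpha\ip f{\varphi-p_k}+\alpha^2+X_k. \]
Since $20m\gamma N<0.001$, we have $\sum_kX_k\le1$ with probability at least $0.999$. In that event, summing over $k$ gives
\[ 2\alpha N\ip f{\varphi-\bar p}\le\|\varphi\|^2+N\alpha^2+1=3. \]
That is, $\ip f{\bar p}\ge\ip f\varphi-3\eps/4$.

For uniform $t\in[-1,1]$ we have $\E_t[h_t]=\bar p$, so some $t$ has $\ip f{h_t}\ge\ip f{\bar p}$. The error of a Boolean function $g$ is $(1-\ip fg)/2$. So this $h_t$ has error at most $\opt_w(f)+\eps/4+3\eps/8$. The family $\{h_t\}$ has VC dimension at most $1$, so with probability at least $0.999$ the choice in Step~3 loses at most a further $\eps/4$. The total error is less than $\opt_w(f)+\eps$, with probability at least $0.99$. \hfill$\square$

\begin{proof}[Proof of Corollary~\ref{cor:dnf}]
Given $M$ and $\eps\ge1/\polylog(Md)$, let $w=\lceil\log(2Md/\eps)\rceil$. Deleting all terms or rules wider than $w$ changes at most an $M2^{-w}\le\eps/2$ fraction of the values. Apply Theorem~\ref{thm:agnostic} with a constant $c$ such that $w^{-c}\le\eps/2$.
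\end{proof}

\section{Lower bounds}\label{sec:lb}

The following known arguments show that Theorem~\ref{thm:exact} is tight. Let $d\ge2S$. As in~\cite{GNSTW16}, read the first $S-1$ features as an address, and let each address select any one of the other $d-S+1$ features as the output. This gives $(d-S+1)^{2^{S-1}}$ distinct functions of sensitivity at most $S$. A deterministic algorithm with $Q$ queries has at most $2^Q$ outputs. By averaging over its random bits, any algorithm that identifies each of these functions with probability $0.99$ needs $\Omega(2^S\log d)$ queries. Also, every function of $S$ features has sensitivity at most $S$, and by Shannon's counting argument some of them need circuits of size $\Omega(2^S/S)$.

For counterfactuals, \cite{BKLT22a} show that $\Omega\big(\binom S\Delta\big)$ queries can be needed to find one at distance $\Delta$, and separately that $\Omega(\log d)$ can be needed. Taking $\Delta=\lfloor S/2\rfloor$ gives a worst-case bound of $2^{\Omega(S)}+\Omega(\log d)$.

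\begin{proof}[Proof of Corollary~\ref{cor:count}]
The circuits exist because the algorithm of Theorem~\ref{thm:exact} succeeds with positive probability. There are $(d+K)^{O(K)}$ circuits of size $K$ on $d$ features, which is $d^{\,2^{O(S)}}$ for $K=2^{O(S)}$. The addressing functions give the matching lower bound.
\end{proof}

\section{Functions over general feature spaces}\label{sec:general}

Let $f:X^d\to\zo$ have sensitivity at most $S\le d$, where $X$ is a finite set with $|X|\ge2$. No ordering on $X$ is needed. Let $k=\lceil\log|X|\rceil$, and encode each feature through a surjection $\zo^k\to X$. A bit can be sensitive only if the feature that it encodes is sensitive. So the encoded model has sensitivity at most $kS$, and Theorem~\ref{thm:exact} recovers $f$ exactly with $|X|^{O(S)}\log d$ queries in time $|X|^{O(S)}\poly(d)$. The exponent is optimal up to a constant factor, because there are $2^{|X|^S}$ functions of the first $S$ features.

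\section{Conclusion}

We have shown that models of logarithmic sensitivity can be copied exactly in polynomial time. In polynomial time one can also approximate any model nearly as well as the best polynomial-size DNF does. Neither algorithm needs a sparse Fourier approximation of the model.

Several questions remain. The constants in our exponents are very large, and it would be useful to have small ones. Our hypotheses are general circuits: does every function of sensitivity $S$ have a formula of depth $O(S)$? Can all functions of total influence $K$ be agnostically learned to constant error in time $2^{O(K)}\poly(d)$, as the Fourier entropy--influence conjecture would imply? Finally, how far below $1/\polylog(d)$ can the error in Corollary~\ref{cor:dnf} be pushed in polynomial time?

\end{document}
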